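\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\Po}{\mathrm{Po}}

\begin{document}

\title[Random sorting networks of type B]{The signed Little map and random sorting networks of type $B$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the scaling limit of a uniformly random reduced word for the longest signed permutation. With probability tending to one, every wire is uniformly close to a sine curve, and the curves are distributed according to the Archimedes law. This extends Dauvergne's theorem from type A to type B. We also show that the number of braid moves is asymptotically Poisson, with mean 1 in type A, as conjectured by Reiner, and with mean 2 in type B. The link between the two types is the signed Little map of Billey, Hamaker, Roberts and Young, which on signed permutations with all entries negative runs through the same transition tree as Little's original map.
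\end{abstract}

\maketitle

\section{Introduction}

A \emph{sorting network} is a reduced word for the longest permutation $w_0^A=[n,\dots,2,1]$. Stanley \cite{St} showed that there are as many sorting networks as standard tableaux of staircase shape, and Edelman and Greene \cite{EG} gave a bijection. Little \cite{Li} found another bijection, which follows the transition equation down a tree of permutations by means of \emph{Little bumps}. Hamaker and Young \cite{HY} proved that these bumps preserve the Edelman--Greene recording tableau.

Angel, Holroyd, Romik and Vir\'ag \cite{AHRV} began the study of uniformly random sorting networks, and conjectured that their wires converge to sine curves. The local limit was constructed in \cite{ADHV,GR}, its speeds were studied in \cite{DV}, and the conjecture was proved by Dauvergne \cite{Da}. In another direction, Reiner \cite{Re} showed that a random sorting network admits exactly one braid move on average. He conjectured that the number of braid moves is asymptotically Poisson.

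Much of the combinatorics extends to the group $B_n$ of signed permutations, whose longest element is $w_0^B=[-1,\dots,-n]$. Its reduced words were matched with shifted tableaux by Kra\'skiewicz \cite{Kr} and Haiman \cite{Ha}, and Tenner \cite{Te} computed their mean number of braid moves. Billey, Hamaker, Roberts and Young \cite{BHRY} constructed \emph{signed Little bumps}, and proved that they realize the type C transition equation and preserve the Kra\'skiewicz recording tableau. To our knowledge the scaling limit in type B has remained unknown, and Reiner's conjecture has remained open. A type B network unfolds to a centrally symmetric network on $2n$ wires, but these form a vanishing fraction of all networks, so Dauvergne's theorem does not apply to them.

In this paper we use the signed Little map to compare the two types, and we settle both questions. Write $R(w)$ for the set of reduced words of $w$. Let $a=a_1\cdots a_N$ be uniform in $R(w_0^B)$, where $N=n^2$, and put $\sigma_m=s_{a_1}\cdots s_{a_m}$. For $i\in\pm[n]$, the \emph{trajectory} of wire $i$ is the function $x_i$ on $[0,1]$ given by $x_i(m/N)=\sigma_m^{-1}(i)/n$ and linear interpolation. For $z=(z_1,z_2)$ in the closed unit disk $\DD$, let
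\[
\gamma_z(t)=z_1\cos\pi t+z_2\sin\pi t .
\]
The \emph{Archimedes law} on $\DD$ has density $1/(2\pi\sqrt{1-|z|^2})$. Each of its one-dimensional projections is uniform on $[-1,1]$. Let $\mathcal A$ be the law of $\gamma_z$ when $z$ has the Archimedes law.

\begin{thm}\label{t:sine}
For a uniformly random reduced word of $w_0^B$, the following hold in probability as $n\to\infty$.
\begin{enumerate}
\item The measure $\frac1{2n}\sum_i\delta_{x_i}$ on $C[0,1]$ converges weakly to $\mathcal A$.
\item $\displaystyle\max_{i}\ \min_{z\in\DD}\ \max_{0\le t\le1}|x_i(t)-\gamma_z(t)|\to0$.
\end{enumerate}
\end{thm}

A \emph{braid move} of a reduced word is an occurrence of $k\,(k{+}1)\,k$ or $(k{+}1)\,k\,(k{+}1)$, with $k\ge1$, in three consecutive positions. We write $\Po(\nu)$ for the Poisson law of mean $\nu$, and $\dtv$ for total variation distance.

\begin{thm}\label{t:poisson}
Let $X_n^A$ and $X_n^B$ count the braid moves of uniformly random reduced words of $w_0^A\in S_n$ and $w_0^B\in B_n$. Then
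\[
\dtv(X_n^A,\Po(1))=O(n^{-1/8}),\qquad \dtv(X_n^B,\Po(2))=O(n^{-1/8}).
\]
In particular, Reiner's conjecture holds.
\end{thm}

Both theorems rest on an exact comparison. A \emph{shape} is a sequence $\lambda=(\lambda_1<\dots<\lambda_n)$ of positive integers. In type B it stands for the shifted diagram with row lengths $\lambda_i$. In type A it stands for the ordinary diagram with row lengths $\lambda_i-i$. Note that rows are numbered from the shortest. Let $SST(\lambda)$ and $SYT(\lambda)$ be the sets of standard tableaux on these two diagrams.

\begin{thm}\label{t:tree}
For every $y\in S_n$ there is a finite multiset $\cL(y)$ of shapes such that iterated Little bumps and signed Little bumps give bijections
\[
R(w_0^Ay)\longrightarrow\bigsqcup_{\lambda\in\cL(y)}SYT(\lambda),\qquad
R(w_0^By)\longrightarrow\bigsqcup_{\lambda\in\cL(y)}SST(\lambda).
\]
Each bijection sends a word to its recording tableau.
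\end{thm}

For the underlying identity of Stanley symmetric functions, compare \cite[Section 3]{BH}; we do not claim that identity as new. Theorem~\ref{t:tree} shows that a fixed word near level $\alpha n$ has nearly the same probability in the two types, up to a change of clock. It says nothing about words containing the letter $0$, and such letters appear long before a wire has revealed its speed. We get around this by showing that local statistics are analytic in time, so that they are determined by fixed words. The result is the following, where $Y$ is the type A local limit recalled in Theorem~\ref{t:localA}.

\begin{thm}\label{t:local}
Let $T\ge0$ and $j/n\to\alpha\in(0,1)$. In type B, the displacement $\sigma_{\lfloor Tn\rfloor}^{-1}(j)-j$ converges in distribution to $Y(T\sqrt{1-\alpha^2})$.
\end{thm}

Several ideas are borrowed. The passage from local speeds to sine curves uses the energy principle of Rahman, Vir\'ag and Vizer \cite{RVV}. The monotonicity of hook ratios is in the spirit of \cite{ADHV}. The commutator expansion is the standard one for quantum spin systems \cite{Ro}, and our treatment of exceptional wires parallels the minimal flux paths of \cite{Da}. Theorem~\ref{t:sine} takes two results on type A networks as input, stated below as Theorems~\ref{t:localA} and~\ref{t:row}. Theorem~\ref{t:poisson} uses neither.

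Section~\ref{s:back} collects the results we quote. Section~\ref{s:tree} proves Theorem~\ref{t:tree} and derives estimates from it. Theorems~\ref{t:local}, \ref{t:sine} and~\ref{t:poisson} are proved in Sections~\ref{s:local}, \ref{s:sine} and~\ref{s:braid}, respectively. Section~\ref{s:open} lists some open problems.

\section{Background}\label{s:back}

Right multiplication acts on positions, and $\ell$ denotes Coxeter length. We write $(N)_K=N(N-1)\cdots(N-K+1)$. The letters $C,C_0,C_1$ denote absolute constants, and $C$ may change from line to line.

\subsection{Type A}
We work with permutations of $\ZZ$ that move finitely many points. Let $t_{ij}$ be the transposition of $i$ and $j$, and let $s_i=t_{i,i+1}$. For $i<r$, we have $\ell(vt_{ir})=\ell(v)+1$ exactly when $v(i)<v(r)$ and no position between $i$ and $r$ holds a value between these two. Let $Q(a)$ be the recording tableau of $a$ under Edelman--Greene row insertion.

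If $(r,s)$ is the lexicographically largest inversion of $w$, put $v=wt_{rs}$ and
\[
\cT_A(w)=\{vt_{ir}: i<r,\ \ell(vt_{ir})=\ell(w)\}.
\]

\begin{thm}[\cite{Li,HY}]\label{t:littleA}
The Little bump at $(r,s)$ is a bijection from $R(w)$ to $\bigsqcup_{w'\in\cT_A(w)}R(w')$, and it preserves $Q$.
\end{thm}

Let $d_j=\#\{i<j:w(i)>w(j)\}$ and $c_i=\#\{j>i:w(j)<w(i)\}$. Let $\mu^-(w)$ be the partition with parts $d_j$, and let $\mu^+(w)$ be the conjugate of the partition with parts $c_i$.

\begin{thm}[{\cite[Theorem 4.1]{St}, \cite{EG}}]\label{t:dom}
For $a\in R(w)$, the partition underlying $Q(a)$ lies between $\mu^-(w)$ and $\mu^+(w)$ in dominance order. If $\mu^-(w)=\mu^+(w)$, then $Q$ is a bijection from $R(w)$ to the standard tableaux on this partition. This is the case when $w$ has at most one descent.
\end{thm}

\subsection{Type B/C}
Let $B_\infty=\bigcup_n B_n$. Here $t_{ij}$ exchanges $i$ with $j$ and $-i$ with $-j$, and $s_0=t_{-1,1}$. By \cite[Section 8.1]{BB},
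\begin{equation}\label{e:length}
\ell(w)=\#\{0<i<j:w(i)>w(j)\}+\sum_{i>0,\ w(i)<0}|w(i)|,
\end{equation}
and for $i<r$ we have $\ell(vt_{ir})>\ell(v)$ exactly when $v(i)<v(r)$. Let $Q'(a)$ be the Kra\'skiewicz recording tableau of $a$.

Call $w$ \emph{increasing} if $w(1)<w(2)<\cdots$. If $w$ is not increasing, let $(r,s)$ be its lexicographically largest inversion with $0<r<s$. Put $v=wt_{rs}$ and
\[
\cT_B(w)=\{vt_{ir}: i<r,\ i\ne0,\ \ell(vt_{ir})=\ell(w)\}.
\]

\begin{thm}[{\cite[Theorems 1.1 and 1.2]{BHRY}}]\label{t:littleB}
The signed Little bump at $(r,s)$ is a bijection from $R(w)$ to $\bigsqcup_{w'\in\cT_B(w)}R(w')$, and it preserves $Q'$.
\end{thm}

Iterating $w\mapsto\cT_B(w)$ produces a finite tree whose leaves are increasing \cite{Bi}. If $w$ is increasing with negative entries $-\lambda_n,\dots,-\lambda_1$, then $Q'$ is a bijection from $R(w)$ to $SST(\lambda)$ \cite{Kr,BH}. A word is \emph{unimodal} if it strictly decreases and then strictly increases. The longest row of $Q'(a)$ has the same length as the longest unimodal subword of $a$ \cite{Kr}. In both types, the recording tableau of $a_1\cdots a_m$ is the restriction of that of $a$ to the entries $1,\dots,m$.

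\subsection{Random sorting networks}
When we treat both types together, $w_0$ is the longest element, $N$ is its length $N_A=\binom n2$ or $N_B=n^2$, and $a$ is uniform in $R(w_0)$. Reversal permutes $R(w_0)$. So does the rotation $a\mapsto a_2\cdots a_Na_1^*$, where $k^*=n-k$ in type A and $k^*=k$ in type B. Hence $a$ is \emph{stationary}: any $K$ consecutive letters, read in either direction, have the law of $a_1\cdots a_K$. In particular, $\sigma_m$ and $\sigma_m^{-1}$ have the same law.

\begin{thm}[\cite{ADHV,DV,Da}]\label{t:localA}
There is an integer-valued process $(Y(t))_{t\ge0}$ with the following properties.
\begin{enumerate}
\item In type A, if $T\ge0$ and $j/n\to\alpha\in(0,1)$, then $\sigma^{-1}_{\lfloor Tn\rfloor}(j)-j$ converges in distribution to $Y\bigl(2T\sqrt{\alpha(1-\alpha)}\bigr)$.
\item The limit $S=\lim_{t\to\infty}Y(t)/t$ exists almost surely and has the arcsine law on $[-\pi,\pi]$. In particular, $\EE S^2=\pi^2/2$.
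\end{enumerate}
\end{thm}

\begin{thm}[\cite{AHRV}]\label{t:row}
Fix $0<t<1$. In a uniform standard tableau on the staircase $(n-1,\dots,1)$, the number of entries at most $tN_A$ in the longest row, divided by $n$, converges in probability to $\sqrt{t(2-t)}$.
\end{thm}

\section{Transition trees and the signed Little bijection}\label{s:tree}

We first match the two transition trees by discarding the positive values of a signed permutation.

\begin{proof}[Proof of Theorem~\ref{t:tree}]
Let $\mathcal N$ be the set of $w\in B_\infty$ with $w(i)<0$ for $1\le i\le n$ and $w(i)>0$ for $i>n$. The negative values of such a $w$ occupy the positions $\dots,-n-2,-n-1,1,\dots,n$. Record them in a permutation $\hat w$ of $\ZZ$:
\[
\hat w(i)=\begin{cases}n+1+w(i-n-1)&i\le0,\\ n+1+w(i)&1\le i\le n,\\ i&i>n.\end{cases}
\]
The inversions counted in \eqref{e:length} correspond to the inversions of $\hat w$ with both ends positive or both ends nonpositive. Every other inversion of $\hat w$ corresponds to a pair $c<b$ with $b$ in $\{|w(1)|,\dots,|w(n)|\}$ and $c$ a positive integer outside this set. There are $\sum_{i\le n}|w(i)|-\binom{n+1}2$ such pairs. Therefore
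\begin{equation}\label{e:hat}
\ell(w)=\ell(\hat w)+\tbinom{n+1}2\qquad(w\in\mathcal N).
\end{equation}

Call $w\in\mathcal N$ \emph{tidy} if $\hat w$ increases on the nonpositive integers, that is, if $w(n+1)<w(n+2)<\cdots$. The element $w_0^By$ is tidy, and its image is $w_0^Ay$.

Suppose that $w$ is tidy and not increasing. Its largest inversion $(r,s)$ has $s\le n$, and it is also the largest inversion of $\hat w$. Let $v=wt_{rs}$, so that $\hat v=\hat wt_{rs}$. If $-n\le i\le-1$, then $v(i)>0>v(r)$, so $vt_{ir}\notin\cT_B(w)$. For every other nonzero $i<r$ we have $vt_{ir}\in\mathcal N$, with image $\hat vt_{i'r}$, where $i'=i$ if $i>0$ and $i'=i+n+1$ if $i<-n$. By \eqref{e:hat}, the map $w'\mapsto\hat w'$ is a bijection from $\cT_B(w)$ to $\cT_A(\hat w)$.

The children of $w$ are again tidy. This is clear if $i'>0$. If $i'\le0$, then $\hat v(i')$ must be the largest value below $\hat v(r)$ in a nonpositive position, and replacing it by $\hat v(r)$ keeps those values in order.

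Thus the transition tree of $w_0^By$ is carried onto a transition tree for $w_0^Ay$. A leaf has the form $w=[-\lambda_n,\dots,-\lambda_1,\dots]$ for a shape $\lambda$, and $Q'$ is a bijection from $R(w)$ to $SST(\lambda)$. The permutation $\hat w$ has no descent except possibly at $0$, and $\mu^-(\hat w)$ has parts $\lambda_i-i$. So $Q$ is a bijection from $R(\hat w)$ to $SYT(\lambda)$. Let $\cL(y)$ be the multiset of shapes at the leaves, and apply Theorems~\ref{t:littleA} and~\ref{t:littleB} at each internal vertex.
\end{proof}

Let $\tau=(1,3,\dots,2n-1)$. Let $\varepsilon_i$ be the $i$th unit vector, and put $y_k=s_ks_{k+1}s_k$ for $1\le k\le n-2$.

\begin{lem}\label{l:support}
\begin{enumerate}
\item If $y\in S_n$ fixes every point outside $[p,q]$, then every $\lambda\in\cL(y)$ has $\lambda_i=\tau_i$ for $i\notin[p,q]$.
\item We have $\cL(\mathrm{id})=\{\tau\}$. With $\kappa_k=\varepsilon_{k+1}+2\varepsilon_{k+2}$, we have $\cL(y_k)=\{\tau-\kappa_k\}$, and $\cL(y_ky_l)=\{\tau-\kappa_k-\kappa_l\}$ for $|k-l|\ge3$.
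\end{enumerate}
\end{lem}

\begin{proof}
Let $w=w_0^Ay$, and suppose that $y$ preserves $\{1,\dots,k\}$. Let $M$ be the number of inversions of $w$ whose right end exceeds $k$. The $n-k$ largest parts of $\mu^-(w)$ have sum at least $\sum_{j>k}d_j=M$. We have $c_i\ge n-k$ for $i\le k$, and $c_i<n-k$ for $i>k$. So the $n-k$ largest parts of $\mu^+(w)$ have sum
\[
\sum_i\min(c_i,n-k)=k(n-k)+\sum_{i>k}c_i=M.
\]
By Theorem~\ref{t:dom}, every $\lambda\in\cL(y)$ has $\sum_{i>k}(\lambda_i-i)=M$. Equivalently, $\sum_{i>k}(\tau_i-\lambda_i)$ is the number of inversions of $y$ with both ends greater than $k$. This number is $0$ for $k\ge q$ and $\ell(y)$ for $k<p$, which proves (1).

In (2), the inversions of $w$ are the pairs that lie in different blocks of a partition of $[n]$ into intervals. They form a Young diagram with rows $d_j$ and columns $c_i$, so $\mu^-(w)=\mu^+(w)$. Moreover $d_j$ is one less than the first element of the block of $j$, which gives the stated shapes.
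\end{proof}

In particular, the recording tableau of a uniform network is uniform of shape $\tau$. Let $\|\lambda\|$ be the number of cells of $\lambda$ in the type under consideration, and let $Z(\lambda)$ be its number of standard tableaux divided by $\|\lambda\|!$. The formulas of Frobenius and Schur read
\begin{equation}\label{e:hook}
Z_A(\lambda)=\frac{\prod_{i<j}(\lambda_j-\lambda_i)}{\prod_i(\lambda_i-1)!},\qquad
Z_B(\lambda)=\frac{Z_A(\lambda)}{\prod_i\lambda_i\prod_{i<j}(\lambda_i+\lambda_j)}.
\end{equation}
If $b$ is a reduced word of length $K$ for $y\in S_n$, its completions to a network correspond by reversal to $R(w_0y)$. So Theorem~\ref{t:tree} gives, in both types,
\begin{equation}\label{e:prob}
P(b):=\PP(a_1\cdots a_K=b)=\frac1{(N)_K}\sum_{\lambda\in\cL(y)}\frac{Z(\lambda)}{Z(\tau)}.
\end{equation}
If $b$ is not reduced, then $P(b)=0$.

\begin{lem}\label{l:ratio}
Fix $K$, let $j/n\to\alpha\in(0,1)$, and put $\theta=\frac12\sqrt{(1+\alpha)/\alpha}$. Then $P_B(b)=(\theta^K+o(1))P_A(b)$, uniformly over words $b$ of length $K$ with letters in $[j-K,j+K-1]$.
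\end{lem}

\begin{proof}
Let $\lambda$ be a shape in \eqref{e:prob}. By Lemma~\ref{l:support}, $\lambda_i=\tau_i$ for $|i-j|>K$. As $\lambda$ is increasing, the differences $\tau_i-\lambda_i$ are bounded in terms of $K$, and their sum is $K$. By \eqref{e:hook},
\[
\log\frac{Z_B(\lambda)/Z_B(\tau)}{Z_A(\lambda)/Z_A(\tau)}
=\sum_i(\tau_i-\lambda_i)\sum_{i'=1}^n\frac1{\tau_i+\tau_{i'}}+o(1)
=\frac K2\log\frac{1+\alpha}\alpha+o(1).
\]
Finally, $(N_A)_K/(N_B)_K\to2^{-K}$.
\end{proof}

Now delete the entries of a uniform standard tableau in decreasing order. In type B we allow rows to become empty. When the current shape is $\lambda$, the next cell leaves row $i$ with probability $\rho_\lambda(i)/\|\lambda\|$, where $\rho_\lambda(i)=Z(\lambda-\varepsilon_i)/Z(\lambda)$. Explicitly,
\[
\rho^A_\lambda(i)=(\lambda_i-1)\prod_j\Bigl(1-\frac1{\lambda_i-\lambda_j}\Bigr),\qquad
\rho^B_\lambda(i)=\lambda_i\prod_j\frac{1-1/(\lambda_i-\lambda_j)}{1-1/(\lambda_i+\lambda_j)},
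\]
where the products run over $j\ne i$ with $\lambda_j>0$. Each factor is nonnegative and increases when $\lambda_j$ is lowered. In type B, the factors with $\lambda_j<\lambda_i$ are at most $1$, so dropping one when its row empties does not lower the product. This gives two properties.
\begin{itemize}
\item[(M1)] The rate $\rho_\lambda(i)$ does not decrease when cells are removed from other rows.
\item[(M2)] For every shape $\lambda$ we have $\rho^B_\lambda(i)\ge\rho_\lambda^A(i)$.
\end{itemize}
Let $\omega_k=\binom{2k}k4^{-k}$, which is of order $(k+1)^{-1/2}$. Then
\begin{align*}
\rho^A_\tau(i)&=(2i-2)\,\omega_{i-1}\,(2n-2i+1)\,\omega_{n-i},\\
\rho^B_\tau(i)&=(2i-1)\,\omega_{i-1}^2\,(2n-2i+1)\,\frac{\omega_{n-i}}{\omega_{n+i-1}}\cdot\frac{4i-3}{4i-2}.
\end{align*}
Hence $\rho_\tau(i)/N\le C_0/n$ in both types.

\begin{lem}\label{l:window}
Let $1\le p<q\le n$. In both types, the probability that $K$ given consecutive letters of $a$ all lie in $[p,q-1]$ is at most $(C_0(q-p+1)/n)^K$.
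\end{lem}

\begin{proof}
By stationarity we may take the last $K$ letters. If they lie in $[p,q-1]$, then the other letters form a reduced word of $w_0y$, where $y\in S_n$ fixes every point outside $[p,q]$. By Theorem~\ref{t:tree} and Lemma~\ref{l:support}, the $K$ largest entries of the recording tableau of $a$ then lie in rows $p,\dots,q$.

Suppose that some deletions, all in these rows, have led from $\tau$ to $\lambda$. By (M1), the next deletion is in these rows with probability
\[
1-\sum_{i\notin[p,q]}\frac{\rho_\lambda(i)}{\|\lambda\|}\le1-\sum_{i\notin[p,q]}\frac{\rho_\tau(i)}N=\sum_{i=p}^q\frac{\rho_\tau(i)}N\le\frac{C_0(q-p+1)}n.\qedhere
\]
\end{proof}

\section{Commutators and the local limit}\label{s:local}

In this section we pass from words of bounded length to words of length $Tn$. Fix a position $j\in[n]$ and a value $j'$. Let $F(\sigma)$ be the indicator of $\sigma(j)=j'$, and put $e_m=\EE F(\sigma_m)$. Let $\Delta$ be the forward difference in $m$.

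\begin{lem}\label{l:diff}
Let $1\le K<j$ and $m+K\le N$, and let $W$ be the set of letters in $[j-K,j+K-1]$. In both types,
\begin{equation}\label{e:diff}
\Delta^Ke_m=\sum_{i=0}^K(-1)^{K-i}\binom Ki\,\EE\bigl[F(\sigma_{m+i})\,\mathbf 1\{a_{m+1},\dots,a_{m+K}\in W\}\bigr].
\end{equation}
Consequently $|\Delta^Ke_m|\le(C_1K/n)^K$.
\end{lem}

\begin{proof}
Consider the vector space with the group elements as a basis. Let $\su_k$ send $w$ to $ws_k$ if this is longer than $w$, and to $0$ otherwise. Put $\sU=\sum_k\su_k$ and $\sU_W=\sum_{k\in W}\su_k$, and regard $F$ as a diagonal operator. Let $\langle G\rangle$ be the coefficient of $w_0$ in $G(\mathrm{id})$, divided by $|R(w_0)|$. Then $e_m=\langle\sU^{N-m}F\sU^m\rangle$. With $\partial G=G\sU-\sU G$, it follows that
\[
\Delta^Ke_m=\langle\sU^{N-m-K}(\partial^KF)\,\sU^m\rangle.
\]
The operator $\su_k$ commutes with $F$ unless $k\in\{j-1,j\}$, and it commutes with $\su_l$ unless $|k-l|=1$. By induction, $\partial^iF$ is a polynomial in $F$ and $\su_{j-i},\dots,\su_{j+i-1}$. So $\sU$ may be replaced by $\sU_W$ in each of the $K$ commutators, which gives
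\[
\partial^KF=\sum_{i=0}^K(-1)^{K-i}\binom Ki\sU_W^{K-i}F\sU_W^i.
\]
This is \eqref{e:diff}. Since $0\notin W$, Lemma~\ref{l:window} bounds it in absolute value by $2^K(C_0(2K+1)/n)^K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Fix $d\in\ZZ$ and take $j'=j+d$. In each type, define
\[
\phi_n(T)=\sum_m\binom Nm\xi^m(1-\xi)^{N-m}e_m,\qquad \xi=Tn/N\in[0,1].
\]
Since $|\Delta e_m|\le C_1/n$, and the binomial law has mean $Tn$ and variance at most $Tn$, we have $\phi_n(T)-e_{\lfloor Tn\rfloor}\to0$ for fixed $T$. Differentiation gives
\[
\phi_n^{(K)}(T)=\frac{n^K(N)_K}{N^K}\sum_m\binom{N-K}m\xi^m(1-\xi)^{N-K-m}\Delta^Ke_m.
\]
Thus $|\phi_n^{(K)}|\le(C_1K)^K$ throughout the domain, as soon as $j>K$.

For $m=0$, the right side of \eqref{e:diff} is a linear combination of the probabilities $P(b)$ with $b\in W^K$. Its coefficients are bounded by $2^K$ and are the same in both types. For fixed $K$ there are boundedly many words $b$, and each has $P(b)=O(n^{-K})$. By Lemma~\ref{l:ratio}, every derivative of
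\[
h_n(T)=\phi^B_n(T)-\phi^A_n(\theta T)
\]
at $T=0$ therefore tends to $0$. Also $h_n(0)=0$.

By the Arzel\`a--Ascoli theorem, every subsequence of $(h_n)$ has a further subsequence that converges, with all derivatives, locally uniformly on $[0,\infty)$. The limit $h$ satisfies $|h^{(K)}|\le(1+\theta^K)(C_1K)^K$ everywhere, so it is real analytic. It vanishes to infinite order at $0$, so $h=0$. Hence $h_n(T)\to0$ for every $T$.

Recall that $\sigma_m$ and $\sigma_m^{-1}$ have the same law. By Theorem~\ref{t:localA}, the type B probability of $\sigma_{\lfloor Tn\rfloor}^{-1}(j)-j=d$ tends to $\PP\bigl(Y(2\theta T\sqrt{\alpha(1-\alpha)})=d\bigr)$. Finally, $2\theta\sqrt{\alpha(1-\alpha)}=\sqrt{1-\alpha^2}$.
\end{proof}

The same lemma gives a moment bound that includes the wires near the center. In type B, let $I$ be uniform in $\pm[n]$ and independent of $a$, and put $D_m=\sigma_m^{-1}(I)-I$. Given $a$, the position $\sigma_m^{-1}(I)$ is uniform. So stationarity shows that $D_{m+k}-D_m$ has the law of $D_k$.

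\begin{lem}\label{l:moment}
We have $\|D_m\|_4\le C(1+m/n)$ for all $m\le N$.
\end{lem}

\begin{proof}
By Minkowski's inequality it suffices to treat $m\le n/(4eC_1)$, with $n$ large. We claim that for such $m$ and all $j,j'\in\pm[n]$,
\[
\PP(\sigma_m(j)=j')\le8\cdot2^{-d},\qquad d=|j-j'|.
\]
The left side is unchanged when $j$ and $j'$ are exchanged, or when both are negated. So assume $j\ge|j'|$. We may also assume $d\ge4$. Put $K=\lfloor d/2\rfloor-1$, so that $1\le K<j$. At least $d-1$ letters are needed to move a wire from $j'$ to $j$, so $e_0=\dots=e_{K-1}=0$. Summing the bound of Lemma~\ref{l:diff} $K$ times gives
\[
e_m\le\binom mK\Bigl(\frac{C_1K}n\Bigr)^K\le\Bigl(\frac{eC_1m}n\Bigr)^K\le4^{-K}\le8\cdot2^{-d}.
\]
This proves the claim, and the claim bounds $\EE D_m^4$.
\end{proof}

\section{Sine curves}\label{s:sine}

We now work in type B. Extend the trajectories to $\mathbb R$ by $x_i(t+1)=-x_i(t)$. Since $w_0^B$ is central, these are the trajectories of the periodic word $\cdots aaa\cdots$, which is again stationary.

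\begin{proof}[Proof of Theorem~\ref{t:sine}(1)]
Lemma~\ref{l:moment} gives $\|x_I(t)-x_I(s)\|_4\le C(|t-s|+1/n)$. We also have the deterministic bound $|x_I(t)-x_I(s)|\le2n|t-s|$. For $|t-s|\le1/n$, take the geometric mean of the two bounds. We obtain $\EE|x_I(t)-x_I(s)|^4\le C|t-s|^2$ for all $s,t\in[0,1]$. By Kolmogorov's criterion, the laws of $x_I$ are tight. Let $x$ be a subsequential limit.

Fix $T>0$, and let $V_T=Y(T\sqrt{1-\alpha^2})$, where $\alpha$ is uniform on $(0,1)$ and independent of $Y$. By Theorem~\ref{t:local}, $|D_{\lfloor Tn\rfloor}|$ converges in distribution to $|V_T|$. By Lemma~\ref{l:moment}, the second moments converge and $\|V_T\|_4\le C(1+T)$. Cut a time interval of length $h$ into blocks of $\lfloor Tn\rfloor$ letters. There are about $hn/T$ blocks, so Minkowski's inequality gives
\[
\|x(t+h)-x(t)\|_2\le h\|V_T\|_2/T.
\]
As $T\to\infty$, the variables $V_T/T$ stay bounded in $L^4$ and converge almost surely to $\sqrt{1-\alpha^2}\,S$. This limit has second moment $\frac23\cdot\frac{\pi^2}2$. Therefore
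\begin{equation}\label{e:energy}
\EE\,(x(t+h)-x(t))^2\le\pi^2h^2/3.
\end{equation}

Since $x(t+1)=-x(t)$, we can expand $x(t)=\sum_{k\text{ odd}}\zeta_ke^{i\pi kt}$ in $L^2$. Each $x(t)$ is uniform on $[-1,1]$, so $\sum_k\EE|\zeta_k|^2=1/3$. Integrating \eqref{e:energy} over $t$ gives
\[
\sum_k4\sin^2(\pi kh/2)\,\EE|\zeta_k|^2\le\pi^2h^2/3.
\]
Divide by $\pi^2h^2$ and let $h\to0$. By Fatou's lemma, $\sum_kk^2\,\EE|\zeta_k|^2\le1/3$. Hence $\zeta_k=0$ almost surely for $|k|>1$, and $x=\gamma_z$ for a random $z\in\mathbb R^2$.

The random measures $\eta_n=\frac1{2n}\sum_i\delta_{x_i}$ are tight, because their means are. Let $\eta$ be a subsequential limit. Its mean is a limit of laws of $x_I$, so almost surely $\eta$ is carried by the curves $\gamma_z$. The time marginals of $\eta_n$ converge to the uniform law deterministically. So under $\eta$, every one-dimensional projection of $z$ is uniform on $[-1,1]$. By the Cram\'er--Wold theorem, $\eta=\mathcal A$.
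\end{proof}

This leaves $o(n)$ wires uncontrolled. We first show that none of them crosses the whole network in less than unit time. Let
\[
M_n(t)=\max_i\ \sup_{|s-s'|\le t}|x_i(s)-x_i(s')|.
\]

\begin{lem}\label{l:fast}
For each $0<t<1$ there is $c>0$ such that $\PP(M_n(t)>2-c)\to0$.
\end{lem}

\begin{proof}
Choose $t<t_1<t_2<t_3<1$, and let $m=\lfloor t_1N_B\rfloor$. There are boundedly many blocks of $m$ consecutive letters such that, modulo $1$, every time interval of length $t$ lies in one of them. By stationarity it suffices to consider $a_1\cdots a_m$.

A wire that moves more than $n$ places goes between positions $j>0$ and $-j'<0$. Along the way it uses a unimodal subword of length $j+j'-1$. So it suffices to show that, for some $c>0$, the longest row of $Q'(a_1\cdots a_m)$ is at most $(2-c)n$ with probability tending to $1$.

In each type, run the continuous-time chain on shapes that starts at $\tau$ and removes a cell from row $i$ at rate $\rho_\lambda(i)$. Its jump chain deletes the entries of a uniform tableau in decreasing order. Its total rate is $\|\lambda\|$, so the number of cells left at time $u$ is binomial with parameters $N$ and $e^{-u}$.

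Suppose that $\lambda^B\le\lambda^A$ in every coordinate, with equality in coordinate $i$. By (M1) and (M2), row $i$ loses a cell at least as fast in type B as in type A. So the two chains can be coupled with $\lambda^B\le\lambda^A$ at all times.

Stop them when $e^{-u}=t_2$. With probability tending to $1$, the type B shape has at least $m$ cells, and the type A shape has at most $t_3N_A$ cells. The longest row of $Q'(a_1\cdots a_m)$ is then at most $\lambda_n^B\le\lambda_n^A$. By Theorem~\ref{t:row}, this is at most $n\bigl(1+\sqrt{t_3(2-t_3)}+o(1)\bigr)$ in probability, and $\sqrt{t_3(2-t_3)}<1$.
\end{proof}

The next lemma is deterministic.

\begin{lem}\label{l:all}
Consider a sequence of type B networks with $n\to\infty$. Suppose that every $\gamma_z$ with $z\in\DD$ is a uniform limit of trajectories along this sequence, and that $\limsup M_n(t)<2$ for all $t<1$. Choose one wire in each network. Then the chosen trajectories have a subsequence converging uniformly to some $\gamma_z$ with $z\in\DD$.
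\end{lem}

\begin{proof}
Pass to a subsequence along which the graphs of the chosen trajectories converge in the Hausdorff metric on $(\mathbb R/2\ZZ)\times[-1,1]$. Call the limit $\Gamma$. It has a point over every time, and it is invariant under $(t,h)\mapsto(t+1,-h)$. Two wires cross only once per unit time, and some wire is close to any given $\gamma_z$. Hence:
\begin{itemize}
\item[$(*)$] If $z\in\DD$ and $(t_i,h_i)\in\Gamma$ with $t_1<t_2<t_3<t_1+1$, then the three numbers $h_i-\gamma_z(t_i)$ cannot be nonzero with alternating signs.
\end{itemize}
Let $h_0\ge0$ be the maximal height of $\Gamma$. A shift of time rotates $\DD$, so we may assume that $(0,h_0)\in\Gamma$. We will show that $\Gamma$ is the graph of $h_0\cos\pi t$, which implies uniform convergence. We begin with noninteger times.

\emph{Case 1: $h_0<1$.} Suppose that $(t,h)\in\Gamma$ with $0<t<1$ and $h>h_0\cos\pi t$. Choose $\delta>0$ so small that $z=(h_0,\delta)$ is interior to $\DD$ and $h>\gamma_z(t)$. Choose $t'\in(0,t)$ with $\gamma_z(t')>h_0$. Now decrease the first coordinate of $z$ slightly, keeping these strict inequalities. The signs at times $0,t',t$ are then $+,-,+$, contrary to $(*)$. The same argument applies for $-1<t<0$. So $h\le h_0\cos\pi t$ at every point of $\Gamma$ with $0<|t|<1$. The symmetry of $\Gamma$ gives the opposite inequality.

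\emph{Case 2: $h_0=1$.} Here $\Gamma$ contains $(0,1)$ and $(1,-1)$. The hypothesis on $M_n$ shows that it has no point of height $\pm1$ over $(0,1)$. Take points $(t,\cos\varphi)$ and $(t',\cos\varphi')$ of $\Gamma$, with $0<t<t'<1$ and $\varphi,\varphi'\in(0,\pi)$. Apply $(*)$ at times $0,t,t'$. It shows that no interior point $z$ of $\DD$ satisfies both $\gamma_z(t)>\cos\varphi$ and $\gamma_z(t')<\cos\varphi'$. These conditions are open, so no point of the unit circle satisfies both.

On the circle, the two conditions define arcs of radii $\varphi$ and $\pi-\varphi'$, whose centers are at distance $\pi-\pi(t'-t)$. The arcs are disjoint, so $\varphi'-\varphi\ge\pi(t'-t)$. Letting $t\to0$ gives $\varphi'\ge\pi t'$, and letting $t'\to1$ gives $\varphi\le\pi t$. Both bounds hold at every point of $\Gamma$ over $(0,1)$, so each such point has height $\cos\pi t$.

Finally, in either case, suppose that $(0,h)\in\Gamma$ with $h<h_0$. Take $z=(z_1,0)$ with $h<z_1<h_0$. Then $(*)$ fails at times $-\frac14,0,\frac14$.
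\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sine}(2)]
Put all the networks on one probability space. Every subsequence has a further subsequence along which, almost surely, $\eta_n\to\mathcal A$ and $\limsup M_n(t)<2$ for all rational $t<1$. This follows from part (1) and Lemma~\ref{l:fast}. The Archimedes law has support $\DD$, so Lemma~\ref{l:all} applies. Applying it to the wire farthest from $\{\gamma_z:z\in\DD\}$ shows that the maximum in (2) tends to $0$ almost surely along the further subsequence. This gives convergence in probability.
\end{proof}

\section{Braid moves}\label{s:braid}

We treat the two types together. Let $X$ be the number of braid moves of $a$. Its mean $\nu$ is $1$ in type A \cite{Re} and $2-4/n$ in type B \cite{Te}.

Let $q_k$ be the probability that $a_1a_2a_3$ is a reduced word for $y_k$, and put $q=\sum_kq_k$. By stationarity $q=\nu/(N-2)$, which is of order $n^{-2}$. By Lemma~\ref{l:window}, $q_k\le Cn^{-3}$. For $|k-l|\ge3$, let $q_{kl}$ be the probability that $a_1a_2a_3\in R(y_k)$ and $a_4a_5a_6\in R(y_l)$.

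\begin{lem}\label{l:pair}
We have $\sum_{|k-l|\ge3}q_{kl}\le q^2(1+O(1/n))$.
\end{lem}

\begin{proof}
By \eqref{e:prob} and Lemma~\ref{l:support},
\[
\frac{q_{kl}}{q_kq_l}=\frac{(N)_3^2}{(N)_6}\cdot\frac{Z(\tau-\kappa_k-\kappa_l)\,Z(\tau)}{Z(\tau-\kappa_k)\,Z(\tau-\kappa_l)}.
\]
In the second fraction, all factors of \eqref{e:hook} cancel except those that pair a row in $\{k+1,k+2\}$ with a row in $\{l+1,l+2\}$. The logarithm of what remains is a sum of at most eight mixed second differences of $\log|u-u'|$ and $\log(u+u')$. The steps are at most $2$, and $u+u'\ge|u-u'|\ge|k-l|/2$ throughout. So each difference is $O((k-l)^{-2})$. Therefore
\[
q_{kl}=q_kq_l\bigl(1+O((k-l)^{-2})\bigr)\bigl(1+O(1/N)\bigr).
\]
It remains to note that $\sum_{k\ne l}q_kq_l(k-l)^{-2}=O(n^{-5})=O(q^2/n)$.
\end{proof}

Let $m=\lfloor n^{3/4}\rfloor$. Cut $a$ into $J=\lfloor N/m\rfloor$ blocks of $m$ consecutive letters and a remainder. Let $\mathcal F$ be the $\sigma$-field generated by the group elements that the blocks and the remainder represent. Given $\mathcal F$, the blocks are independent uniform reduced words.

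For $2\le k\le n-2$, let $W_k$ be the set of letters in $[k-1,k+2]$. A block has an \emph{isolated triangle} at $k$ if its letters from $W_k$ form a reduced word for $y_k$. Equivalently, the block represents $y_k$ times an element whose reduced words avoid $W_k$. So this event belongs to $\mathcal F$. Isolated triangles at distinct $k$ and $l$ have $|k-l|\ge3$.

The three letters of an isolated triangle commute with all other letters of the block. Given $\mathcal F$, they therefore occupy a uniform $3$-subset of the $m$ positions, and they are consecutive with probability $p=(m-2)/\binom m3$. Likewise, two isolated triangles occupy a uniform pair of disjoint $3$-subsets.

Let $L_j$ be the number of isolated triangles in block $j$, and let $X_j$ be the number of those whose letters are consecutive. Put $\bar L=\binom m3q$, which is of order $n^{1/4}$.

\begin{lem}\label{l:block}
We have $\EE X_j=(m-2)q\,(1-O(m/n))$ and $\EE(L_j-\bar L)^2=O(n^{-1/4})\bar L^2$.
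\end{lem}

\begin{proof}
Fix three consecutive positions in the block. They carry a braid move with probability $q$. Suppose that they carry a word for $y_k$ which is not an isolated triangle. Then either $k=1$, which has probability $O(n^{-3})$, or $k\ge2$ and the block has another letter from $W_k$.

In the second case, suppose that there is such a letter on the right, and fix the distance to the nearest one. The letters in between commute with $s_k$ and $s_{k+1}$, so we can slide the braid across them. This is an injection into the set of networks with four specified consecutive letters in $W_k$. By Lemma~\ref{l:window}, that set has probability $O(n^{-4})$. The left side is symmetric. Summing over $k$ and over the distance, the total loss is $O(mn^{-3})=O(qm/n)$. This proves the first formula.

Since $\EE X_j=p\,\EE L_j$, we get $\EE L_j=\bar L(1-O(m/n))$. Given $\mathcal F$, an ordered pair of isolated triangles occupies the first three and the next three positions of the block with probability $1/\bigl(\binom m3\binom{m-3}3\bigr)$. By stationarity and Lemma~\ref{l:pair},
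\[
\EE L_j(L_j-1)\le\binom m3\binom{m-3}3\sum_{|k-l|\ge3}q_{kl}\le\bar L^2(1+O(1/n)).
\]
Hence $\EE(L_j-\bar L)^2\le\bar L+O(m/n)\bar L^2$. Both $1/\bar L$ and $m/n$ are $O(n^{-1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:poisson}]
Let $X'=\sum_jX_j$, so that $X'\le X$. We have
\[
Jp\bar L=J(m-2)q=\nu+O(1/m).
\]
By Lemma~\ref{l:block}, $\PP(X\ne X')\le\EE X-\EE X'=O(n^{-1/4})$.

Given $\mathcal F$, the $X_j$ are independent with means $pL_j$, and $\EE[X_j(X_j-1)\mid\mathcal F]\le Cp^2L_j^2$. Any nonnegative integer variable $V$ with mean $\mu$ satisfies
\[
\dtv(V,\Po(\mu))\le\EE V(V-1)+\mu^2.
\]
This is trivial for $\mu>1$. For $\mu\le1$, the Bernoulli law of mean $\mu$ is at distance $\EE[V\mathbf 1\{V\ge2\}]$ from $V$, and at distance at most $\mu^2$ from $\Po(\mu)$ \cite{LC}.

So the conditional law of $X'$ is within $Cp^2\sum_jL_j^2$ of $\Po(\Lambda)$, where $\Lambda=p\sum_jL_j$. This error has expectation $O(Jp^2\bar L^2)=O(1/J)$. Moreover $\dtv(\Po(\Lambda),\Po(\nu))\le|\Lambda-\nu|$, and Lemma~\ref{l:block} gives
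\[
\EE|\Lambda-\nu|\le Jp\,\EE|L_1-\bar L|+O(1/m)=O(n^{-1/8}).
\]
Adding the errors gives $\dtv(X,\Po(\nu))=O(n^{-1/8})$. Since $\nu=1$ in type A and $\nu=2-4/n$ in type B, the theorem follows.
\end{proof}

\section{Open Problems}\label{s:open}

\begin{enumerate}
\item Do Theorems~\ref{t:sine} and~\ref{t:poisson} have analogs for uniformly random reduced words in type D? The tableau formulas there count words with weights, so our argument does not apply to the uniform measure.

\item Theorem~\ref{t:local} excludes $\alpha=0$. What is the local limit at the center of a type B network, where each wire meets its mirror image?

\item What is the true rate of convergence in Theorem~\ref{t:poisson}?

\item Is the mean number of braid moves in a uniform reduced word of an arbitrary permutation at most $1$? Can Little bumps supply an injection that proves this?
\end{enumerate}

\end{document}
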